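# The Lee–Huang–Yang formula for fermions with point interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin-1/2 fermions in three dimensions with two-body point interactions of positive scattering length. At low density the particles bind into dimers. We prove that, in the thermodynamic limit, the ground state energy density above the binding energy is given by the two-term Lee–Huang–Yang formula for a Bose gas. The scattering length in this formula is the one for the collision of two dimers.

**Mathematics Subject Classification.** 81V74, 81V73, 81Q10, 82B10

**Keywords.** point interactions, Fermi gas, BEC–BCS crossover, Lee–Huang–Yang formula

## 1 Introduction

Spin-1/2 fermions with zero-range interactions are the standard model of a cold atomic gas near a Feshbach resonance [23]. The interaction is described by one parameter, the scattering length $a$, and the central problem is to determine the equation of state.

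A definition of the model through a weighted Dirichlet form [1] is stable by construction, but Moser and Seiringer [16] showed that it has the free energy density of the ideal gas. The Skornyakov–Ter-Martirosyan form [6, 8] does describe two-body interactions. Its stability was long known only for special particle numbers [5, 17]. Goto [11] recently proved stability for all particle numbers at equal masses, as well as the existence of the thermodynamic limit.

For $a>0$, two particles of opposite spin form a dimer of energy $-2/a^2$, in units where $\hbar=2m=1$. If each spin has small density $\rho$, the energy density is $-2\rho/a^2+O(\rho^{5/3})$ [11]. The dimers are expected to behave like a dilute Bose gas, so that

$$
e(\rho)=-\frac{2\rho}{a^2}+2\pi a_{\rm dd}\,\rho^2\left(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a_{\rm dd}^3}+\dots\right). \tag{1.1}
$$

Here $a_{\rm dd}\approx0.6\,a$ is the dimer–dimer scattering length of Petrov, Salomon and Shlyapnikov [19]. The last term is the correction of Lee, Huang and Yang [13]. Leyronas and Combescot [14] argued by diagramm summation that it is unchanged by the composite nature of the bosons, and it was measured in a Fermi gas in [18].

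For elementary bosons, the leading term was established in [7, 15] and the correction in [22, 9, 2]. For fermion pairs, rigorous results have been obtained within the BCS and Bogoliubov–Hartree–Fock approximations [12, 4]. BCS theory gives $2a$ in place of $a_{\rm dd}$ and has no term of order $\rho^{5/2}$.

We prove (1.1), including its last term, for the many-body problem. The results for bosons cannot be applied directly. The interaction is attractive and singular, the dimers obey no exact commutation relations, and their repulsion comes only from the Pauli principle.

## 2 Model and main results

We take $a$ as the unit of length. Let $\Lambda$ be the torus of side $L$, and let $\mathcal F$ be the fermionic Fock space over $L^2(\Lambda)\otimes\mathbb C^2$, with vacuum $\Omega$ and annihilation operators $\psi_\sigma$, $\sigma=\pm$. The subspace with $N$ particles of each spin is $\mathcal F_N$. Put $h=1-\Delta$ and $h_p=1+p^2$, and let $H_0$ be the second quantization of $h$.

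A *charge* is a function $\xi:\Lambda\to\mathcal F_{N-1}$. It defines the distribution $\delta_\xi=\int\psi_+^*(x)\psi_-^*(x)\xi(x)\,dx$. The *core* consists of the vectors

$$\Psi=w+2H_0^{-1}\delta_\xi,\qquad w\in H^1\cap\mathcal F_N,$$

with $\xi$ smooth in all variables. On it, the energy is

$$
\mathcal E(\Psi)=\langle w,H_0w\rangle-2N\|\Psi\|^2+4\int_0^\infty\Big(\frac{e^{-2t}}{(8\pi t)^{3/2}}\|\xi\|_{L^2}^2-\|e^{-tH_0/2}\delta_\xi\|^2\Big)dt. \tag{2.1}
$$

This is the periodic version of the form in [8, 11]. Indeed, on $\mathbb R^3$ the $t$-integral gives the usual exchange terms and the diagonal term

$$\frac1{2\pi}\Big(\sqrt{N+\tfrac14P^2+\tfrac12\textstyle\sum_jk_j^2}-1\Big),$$

where $P$ is the momentum of the pair in contact and the $k_j$ are the other momenta. The form is continuous for $\xi\in H^{1/2}$ [8], so allowing such charges does not change its infimum.

Let $E(N,L)$ be the infimum of $\mathcal E$ over normalized $\Psi$. Let $e(\rho,L)$ be the lower convex envelope of $N/L^3\mapsto E(N,L)/L^3$. It is the lowest energy density of a state with mean density $\rho$ for each spin.

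The dimer wave function is $\phi(x)=e^{-|x|}/(4\pi|x|)$. In Proposition 6.2 we construct a zero-energy scattering state of two dimers on $\mathbb R^3$. At large separation it is the antisymmetrization of

$$\phi(x_1-y_1)\,\phi(x_2-y_2)\Big(1-\frac{a_{\rm dd}}{|z_1-z_2|}\Big),\qquad z_j=\tfrac12(x_j+y_j),$$

up to rapidly decaying terms. This defines $a_{\rm dd}$, as in [19]. We show that $0<a_{\rm dd}\le2$.

**Theorem 2.1.** *As $\rho\to0$,*

$$
\limsup_{L\to\infty}\left|e(\rho,L)+2\rho-2\pi a_{\rm dd}\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a_{\rm dd}^3}\Big)\right|=o(\rho^{5/2}).
$$

Formula (1.1) follows by scaling. The lower bound also holds at fixed particle number, since $E(N,L)\ge L^3e(N/L^3,L)$. We neither use nor prove condensation in the thermodynamic limit.

Throughout, we put

$$g=4\pi a_{\rm dd},\qquad\mu=g\rho,\qquad\varepsilon(P)=P^2/2,\qquad\int_P=(2\pi)^{-3}\int dP.$$

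The coefficient of $\rho^{5/2}$ in the theorem is then

$$
e_*=\frac12\int_P\Big(\sqrt{\varepsilon^2+2g\varepsilon}-\varepsilon-g+\frac{g^2}{P^2}\Big)=\frac{8g^{5/2}}{15\pi^2}. \tag{2.2}
$$

## 3 Outline of the proof

In Section 4 we write $\mathcal E+2N$ as an integral of squares. This is a quantitative form of Goto's stability bound, which he obtained from spin reflection positivity and a BCS comparison state. The identity was suggested by the theory of noncommutative Dirichlet forms [21].

Section 5 shows that these squares control the pairing of the particles, the motion of the pairs, and their close encounters. Section 6 treats the four-body problem.

For the lower bound we complete squares, in the spirit of [7, 9]. Section 7 reduces the energy to an expression in dimer operators, with an error $o(\rho^{5/2})$. Section 8 bounds that expression using a regularized form of the density and phase variables of [3]. The trial state of Section 9 is the exponential of a polynomial in creation operators. One of its terms plays the role of the soft pairs of Yau and Yin [22].

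We always take $L$ large at fixed $\rho$. Rapidly decaying functions are identified with their periodizations, and momentum sums with integrals. The resulting errors vanish as $L\to\infty$ and are not displayed.

We write $f_x=f(\cdot-x)$ and $\langle x\rangle=(1+x^2)^{1/2}$. The symbol $O^\#$ means $O$ or $O^*$. The operator $\mathcal N_r$ counts the particles within distance $r$ of the origin.

A vector $\Psi$ is *invariant* if it is an eigenvector of the total momentum. We then choose the phase of the translations $\tau_x$ so that $\tau_x\Psi=\Psi$. For any vector $Y$ we put $Y(x)=\tau_xY$. Derivatives, convolutions and multipliers $m(P)$ act on this variable $x$. Fields written without an argument are evaluated at $x=0$.

## 4 The energy as a sum of squares

### 4.1 The identity

Let $u_s$ be the kernel of $e^{-sh}$. For an arbitrary pair $(\Psi,\xi)$ define $Q=(A_+,A_-,B_+,B_-)$ by

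$$
A_\sigma(s,x)=\psi_\sigma(hu_{s,x})\Psi-\sigma\psi^*_{-\sigma}(u_{s,x})\xi(x),\qquad B_\sigma(s,x)=\psi_\sigma(u_{s,x})\xi(x).
$$

When $s$ is not displayed, norms and inner products of such objects include $2\sum_\sigma\int_0^\infty ds$. Put $\mathcal K=\int_\Lambda\|Q(x)\|^2dx$.

**Proposition 4.1.** *On the core, $\mathcal E+2N\|\Psi\|^2=\mathcal K-\epsilon_L\|\xi\|_{L^2}^2$, where $0\le\epsilon_L\le Ce^{-L}$.*

*Proof.* Replacing $e^{-2t}(8\pi t)^{-3/2}$ in (2.1) by $\|u_t\|^2_{L^2(\Lambda)}$ accounts for $\epsilon_L$. By continuity we may assume that $\xi$ has finitely many Fourier modes. The anticommutation relations give

$$
\|A_\sigma(s,x)\|^2+\|B_{-\sigma}(s,x)\|^2=\|\psi_\sigma(hu_{s,x})\Psi\|^2+\|u_s\|_2^2\|\xi(x)\|^2-2\sigma\operatorname{Re}\langle\Psi,\psi^*_\sigma(hu_{s,x})\psi^*_{-\sigma}(u_{s,x})\xi(x)\rangle .
$$

Expand in plane wave Slater determinants. With finitely many exceptions, each determinant in $\delta_\xi$ arises from just one mode of $\xi$ and one created pair $(p,q)$. Let $c$ and $z$ be its coefficients in $\delta_\xi$ and $\Psi$, and let $H\ge h_p+h_q$ be its $H_0$-eigenvalue. Its contribution to $\mathcal K$ has a nonnegative integrand in $s$, and equals

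$$
H|z|^2-4\operatorname{Re}\bar zc+\Big(\frac1{h_p}+\frac1{h_q}\Big)|c|^2=H\Big|z-\frac{2c}H\Big|^2+|c|^2\int_0^\infty\big(2e^{-2th_p}+2e^{-2th_q}-4e^{-tH}\big)dt .
$$

The last integrand is also nonnegative, so sums and integrals can be interchanged. The finitely many exceptional terms are absolutely integrable and are treated by the same completion of the square. ∎

Pairs with finite $\|\Psi\|^2+\|\xi\|_{L^2}^2+\mathcal K$ form a Hilbert space. Let $\mathcal D$ be the closure of the core in it. Since $\mathcal K(w,0)=\langle w,H_0w\rangle$, every pair with smooth charge and finite energy lies in the core.

### 4.2 Dimers

For smooth $f$ put

$$b^*(f)=\sqrt{8\pi}\iint f\big(\tfrac{x+y}2\big)\phi(x-y)\psi_+^*(x)\psi_-^*(y)\,dx\,dy=\int f(z)b^*(z)\,dz .$$

The vector $b^*(f)\Omega$ has norm $\|f\|_2$ and charge $\sqrt{8\pi}f$. Let $q_t$ be the kernel of $e^{-t\varepsilon}$, and let $b_t=q_t*b$. We have

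$$[b(f),b^*(f')]=\langle f,f'\rangle-\Gamma(f,f'),$$

where $\Gamma$ is the second quantization of a product of two pair kernels. Hence $\Gamma(f,f)\ge0$ and $\|\Gamma(f,f')\|\le2\|f\|_2\|f'\|_2$. With $\mathsf n(\Theta)=\sup_{y,\sigma}\|\psi_\sigma(y)\Theta\|$,

$$
\begin{gathered}
\|b^*(f)\Theta\|\le\|f\|_2\|\Theta\|+\|b(f)\Theta\|,\qquad\|b_{1/2}\Theta\|\le C\mathsf n(\Theta),\\
\langle\Theta,\Gamma(f,f)\Theta\rangle\le C\|f\|_2^2\,\mathsf n(\Theta)^2 .
\end{gathered}\tag{4.1}
$$

The first bound holds for any pair kernel, with its $L^2$ norm in place of $\|f\|_2$.

Let $\alpha(z)=\alpha_\sigma(s,z)$ be the one-particle vector $A_\sigma(s,0)$ associated with $b^*_{1/2}(z)\Omega$. We use the same symbol for its annihilation operator. Its Fourier transform is

$$\sigma\sqrt{8\pi}\,e^{-\varepsilon(P)/2}\Big(\frac{h_p}{h_k}e^{-sh_p}-e^{-sh_q}\Big),\qquad P=p+q,\quad k=\tfrac12(p-q).$$

This vanishes at $P=0$. In $q$ it is a symbol of order $-1$, cut off at $|q|\sim s^{-1/2}$. Thus, for every $m$,

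$$
\int\alpha(z)\,dz=0,\qquad\|\langle y\rangle^m\alpha(z)\|_1+s^{1/4}\|\langle y\rangle^m\alpha(z)\|_2\le C_me^{-s/2}\langle z\rangle^{-m}. \tag{4.2}
$$

For a vector $F=q_{1/2}*\tilde F$, write $F_z=\tilde F(z)-\tilde F(0)$ and $\mathcal AF=\int\alpha^*(z)F_z\,dz$. We regard $\mathcal AF$ as having vanishing $B$-components.

**Lemma 4.2.** *For invariant $\Psi$ in the core,*

$$
\langle\mathcal AF,Q\rangle=\tfrac12\langle\nabla F,\nabla b\Psi\rangle+X(F,\xi),\qquad\|\mathcal AF\|^2=\tfrac12\|\nabla F\|^2-X'(F), \tag{4.3}
$$

*where, with $2\sum_\sigma\int ds$ understood,*

$$X(F,\xi)=\int\sigma\langle\psi_{-\sigma}(u_s)F_z,\alpha(z)\xi\rangle\,dz,\qquad X'(F)=\iint\langle\alpha(z')F_z,\alpha(z)F_{z'}\rangle\,dz\,dz'.$$

*Proof.* Normal ordering produces $X$ and $X'$. The remaining terms are vector-valued two-body forms. For numbers $z$ and $c$,

$$
2\int_0^\infty\Big(\frac{h_p}{h_k}e^{-sh_p}-e^{-sh_q}\Big)\big(h_pe^{-sh_p}z-e^{-sh_q}c\big)ds+(p\leftrightarrow q)=\frac{\varepsilon(P)}{h_k}z+\Big(\frac1{h_p}+\frac1{h_q}-\frac2{h_k}\Big)c .
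$$

The last bracket integrates to zero over $k$, which gives (4.3). The calculation is justified by first restricting to $s\ge s_0>0$. ∎

### 4.3 Products and cutoffs

We multiply pairs by

$$(\Psi_1,\xi_1)(\Psi_2,\xi_2)=(\Psi_1\wedge\Psi_2,\ \xi_1\wedge\Psi_2+\Psi_1\wedge\xi_2).$$

The maps $\psi(x)$, $\xi(x)$ and $A$ then obey the Leibniz rule. For $B$ there are the extra terms $\xi_1(x)\wedge\psi_\sigma(u_{s,x})\Psi_2+(1\leftrightarrow2)$.

**Lemma 4.3.** *A product of invariant elements of $\mathcal D$ lies in $\mathcal D$.*

*Proof.* These rules show that the product is continuous for fixed $L$, momenta and particle numbers. Up to closure, the core is spanned by smooth vectors $\Theta$ and by the vectors $b^*(e^{iPx})\Theta$. It therefore suffices to treat two dimers with fixed momenta.

Let $k_j$ be their relative momenta, $h_j=h_{k_j}$, and $\theta_j=\theta(h_j/R)$ for a smooth cutoff $\theta$. Replace the charges $1/h_j$ by $\theta_j/h_j$, and the wave function $1/(h_1h_2)$ by

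$$\frac1{h_1+h_2}\Big(\frac{\theta_1}{h_1}+\frac{\theta_2}{h_2}\Big)=\frac{\theta_2}{h_1h_2}+\frac{\theta_1-\theta_2}{h_1(h_1+h_2)} .$$

When $A$ acts on the first dimer, the first term and the charge contribute a bounded multiple of the one-dimer energy. The second term contributes at most

$$C\sum_{k_1,k_2}\frac{|\theta_1-\theta_2|^2}{h_1(h_1+h_2)^2}\le C,$$

uniformly in $R$. The second dimer is symmetric, and $B$ stays bounded. We obtain a bounded sequence in the core that converges in $L^2$. The claim follows because $\mathcal D$ is weakly closed. ∎

Now let $N=2$, and let $J$ be a smooth function of the four positions, symmetric under exchange of like particles. It acts on $\xi(x)$ and $Q(x)$ with the missing particles placed at $x$.

**Lemma 4.4.** *Suppose that $|\nabla J|+|\nabla^2J|\le\mathsf w$, where $\mathsf w(Y+Y')\le C\langle Y'\rangle^m\mathsf w(Y)$. Then, with all norms including the integral over $x$,*

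$$\|Q(J\Psi,J\xi)-JQ(\Psi,\xi)\|\le C_m(\|\mathsf w\Psi\|+\|\mathsf w\xi\|).$$

*Proof.* The terms containing $\xi$ are bounded using $\int\||y|\langle y\rangle^mu_s\|_2^2\,ds<\infty$. In the term containing $\Psi$, expand $J$ to second order about the position of the annihilated particle. The linear term is the convolution of $(\nabla J)\Psi$ with $y\,hu_s$. It is bounded by Plancherel's theorem, because $\sup_p\int|\nabla_p(h_pe^{-sh_p})|^2ds<\infty$. For the remainder use $\||y|^2\langle y\rangle^mhu_s\|_1\le Ce^{-s/2}$. ∎

These lemmas also apply on $\mathbb R^3$. For translation invariant four-body pairs, the norms are taken per unit volume.

## 5 A priori bounds

### 5.1 Coercivity

Fix $m\ge1$. For a field $Y$, put $|Y|_r=\sup_x\langle x/r\rangle^{-m}\|Y(x)\|$. We also define $W_\sigma=2\int_0^\infty u_s*A_\sigma(s)\,ds$, that is,

$$
W_\sigma(x)=\psi_\sigma(x)\Psi-2\sigma\int_0^\infty\!\!\int u_s(y)\psi^*_{-\sigma}(u_{s,x+y})\xi(x+y)\,dy\,ds. \tag{5.1}
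$$

**Lemma 5.1.** *There is $r_0=r_0(m)$ with the following property. Let $r\ge r_0$ and $|\xi|_r<\infty$, and put*

$$\mathsf e=|W|_r+\Big(\int_1^{4r_0^2}|Q(s)|_r^2\,ds\Big)^{1/2}.$$

*Write $Y\approx Y'$ if $|Y-Y'|_r\le C\mathsf e$. Then, for $|y|\le1$ and rapidly decaying $f\in L^2$,*

$$
\begin{aligned}
\xi(x+y)&\approx\xi(x),&\qquad\psi_\sigma(x)\Psi&\approx\sigma\psi^*_{-\sigma}(\phi_x)\xi(x),\\
\psi_\sigma(f_x)\xi(x)&\approx0,&\psi_-(f_x)\psi_+(x)\Psi&\approx\langle f,\phi\rangle\xi(x).
\end{aligned}\tag{5.2}
$$

*In particular, $\sqrt{8\pi}\,b_t\Psi\approx\xi$ and $\nabla b_t\Psi\approx0$ for fixed $t>0$. Moreover,*

$$
\int_{|x|\le r}\|\mathbf 1(\mathcal N_{2r}\ge1)\xi(x)\|^2dx\le Cr^6\mathsf e^2. \tag{5.3}
$$

*The constants do not depend on $N$, $L$ or $r$.*

*Proof.* Let $p_t=e^tu_t$, $c_t(x)=\psi_-(p_{t,x})$ and $\bar\xi=p_1*\xi$. Put

$$M_1=\sup_{|y|\le1}|\xi(\cdot+y)-\xi|_r,\qquad M_2=|\xi-\bar\xi|_r+|\nabla^2\bar\xi|_r .$$

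Each interval $[T,2T]$ with $1\le T\le r_0^2$ contains a $t$ with $Q(t)\approx0\approx Q(2t)$. We only use such $t$. Comparing $p_t*Q(t)$ with $Q(2t)$ eliminates $\Psi$ and gives

$$
\int p_t(y)\,c_t^\#(x+y)\big(\xi(x+y)-\xi(x)\big)dy\approx0. \tag{5.4}
$$

The relation with $c^*$ comes from $A_+$, and the one with $c$ from $B_-$.

*Step 1: $M_1\le C_1(M_2+\mathsf e)$.* Take $t\in[1,2]$. Shift (5.4) by $z$, expand $\bar\xi$ about $x$, and integrate against a Schwartz function of $z$. Since $y_jp_t=-2t\,\partial_jp_t$, we obtain

$$\Big|\sum_j\psi_-^\#\big((\partial_jf)_x\big)\partial_j\bar\xi(x)\Big|_r\le C_f(M_2+\mathsf e)$$

whenever $\hat f\in C_c^\infty$. Choose $\hat f$ supported within $1/10$ of the $k$-th unit vector, so that $\|\partial_jf-i\delta_{jk}f\|_2\le\|f\|_2/10$. The identity $\|\psi(f)Y\|^2+\|\psi^*(f)Y\|^2=\|f\|_2^2\|Y\|^2$ yields

$$|\partial_k\bar\xi|_r\le\frac{\sqrt2}{10}\sum_j|\partial_j\bar\xi|_r+C(M_2+\mathsf e).$$

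Summing over $k$ proves the claim.

*Step 2: $M_2\le C_2M_1/r_0+C\mathsf e$, with $C_2$ independent of $r_0$.* Take $t\in[r_0^2,2r_0^2]$. By $c_{2t}\xi\approx0$ and (5.4),

$$p_{4t}(0)\,\xi\approx c_{2t}c_{2t}^*\xi\approx c_{2t}\,p_t*(c_t^*\xi).$$

Normal ordering and $c_t\xi\approx0$ now give $\xi\approx Y$, where

$$Y(x)=\iint\frac{p_t(x-y)p_t(x-z)}{p_{4t}(0)}\Big[p_{2t}(y-z)\xi(y)-c_t^*(y)c_t(z)\big(\xi(y)-\xi(z)\big)\Big]dy\,dz .$$

The first term is a convolution of $\xi$. Hence $\nabla^2Y$ involves only differences of $\xi$ over distances of order $\sqrt t$. As $\|c_t\|^2\le Cp_{4t}(0)$, we get $|\nabla^2Y|_r\le Ct^{-1}t^{1/2}M_1$. The claim follows. With $r_0\ge2C_1C_2$ we conclude that $M_1\le C\mathsf e$.

*Step 3: the other relations.* Replacing $\xi(x+y)$ by $\xi(x)$ in (5.1) gives the second relation in (5.2), since $\int\|u_s\|_2\,ds<\infty$. Next, for $t\in[1,2]$,

$$
\|p_t\|_2^2\,\xi(x)\approx-\sigma\psi_\sigma(p_{t,x})\psi_{-\sigma}(hp_{t,x})\Psi. \tag{5.5}
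$$

Apply $\psi_\sigma(f_x)$, let it act first on $\Psi$, and use the second relation. Then $\psi_\sigma(p_{t,x})$ can be anticommuted onto $\xi(x)$, where it gives $B_\sigma$. This proves the third relation. The fourth follows from the second and third.

Finally, let $\beta(x)$ be the multiple of $\psi_-(p_{1,x})\psi_+(p_{1,x})$ for which $\beta\Psi\approx\xi$. By (5.2), $\nabla\beta\Psi\approx0$ and $\psi_\sigma(x+y)\beta(x)\Psi\approx0$ for $|y|\le1$. On the ball $U$ of radius $2r$, the Sobolev inequality gives, for $y\in U$,

$$\int_U\|Y\|^2\le Cr^3\Big(\int_U\|\nabla Y\|^2+\int_{U\cap\{|x-y|\le1\}}\|Y\|^2\Big).$$

Apply this to $Y(x)=\psi_\sigma(y)\mathcal N_{2r}^{-1/2}\beta(x)\Psi$, with $\mathcal N_{2r}^{-1/2}=0$ on the kernel of $\mathcal N_{2r}$. Integrating over $y\in U$ and summing over $\sigma$ gives (5.3). ∎

For invariant $\Psi$ we have $\mathsf e\le C\|Q\|$. In particular $\|\xi\|_{L^2}^2\le C(N\|\Psi\|^2+\mathcal K)$, so the term $\epsilon_L$ in Proposition 4.1 can be ignored from now on.

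### 5.2 Close encounters

**Lemma 5.2.** *Let $\Psi$ be invariant and $r\ge r_0$. Then*

$$
\|\mathbf 1(\mathcal N_r\ge1)\xi\|+\|\mathbf 1(\mathcal N_r\ge2)\psi_\sigma\Psi\|\le Cr^{3/2}\|Q\|. \tag{5.6}
$$

*If $\ell\ge2r^2$ and $n\ge1$, then also*

$$
\begin{aligned}
&\|\mathbf 1(\mathcal N_r\ge1,\,\mathcal N_\ell\ge n)\xi\|+\|\mathbf 1(\mathcal N_r\ge2,\,\mathcal N_\ell\ge n+1)\psi_\sigma\Psi\|\\
&\quad\le C_mr^{3/2}\Big(\|\mathbf 1(\mathcal N_{3\ell}\ge n+1)A\|+\|\mathbf 1(\mathcal N_{3\ell}\ge n-1)B\|+r^{-m}\big(\|Q\|+\mathsf n(\Psi)\big)\Big).
\end{aligned}\tag{5.7}
$$

*Proof.* The bound (5.6) follows from (5.2), (5.3) and invariance.

For (5.7), let $\Pi_j=\mathbf 1(\mathcal N_{2\ell}\ge j)$ and apply Lemma 5.1 to $(\Pi_{n+2}\Psi,\Pi_n\xi)$. For $|x|\le\ell/2$, the fields of this pair are $\Pi_{n+1}W$, $\Pi_{n+1}A$ and $\Pi_{n-1}B$, up to exponentially small tails. For other $x$, the fields entering $\mathsf e$ are bounded by $C(\|\xi\|+\mathsf n(\Psi))$, and the weight is at most $r^{-m}$. We conclude as for (5.6). ∎

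**Lemma 5.3.** *Let $\Psi\in\mathcal F_N$ be normalized and invariant, with $\mathcal K\le2\mu N$ and $\rho$ small. Then $N/L^3\le C\rho$ and $\|Q\|\le C\rho$. If $r$ is a negative power of $\rho$ and $k\ge0$ is radially decreasing, then*

$$
\int k(y)\,\|\mathbf 1(\mathcal N_r\ge1)b_{1/2}(y)\Psi\|\,dy\le Cr^3\rho\int k(y)\ln(2+|y|)\,dy. \tag{5.8}
$$

*Finally, for $s\le1$,*

$$
\|\alpha_\sigma(s,z)\xi\|\le C_ms^{-1/5}\langle z\rangle^{-m}. \tag{5.9}
$$

*Proof.* Let $\mathcal N$ count the particles in a cube of side $\ell\ge1$. By (5.6),

$$\langle\mathcal N\mathbf 1(\mathcal N\ge3)\rangle\le C\ell^6\|Q\|^2 .$$

Taking $\ell^3=\max(1,2L^3/N)$ gives $N/L^3\le C\rho$, and hence $\|Q\|\le C\rho$.

Dividing the cube into $j^3$ parts, with $j\le\ell$, gives $\langle(\mathcal N-2j^3)_+\rangle\le C\ell^6j^{-3}\rho^2$. Summing over dyadic $j$ with weights $j^3$, we find

$$\langle\mathcal N\,\mathbf 1(\mathcal N\ge3)\min(\mathcal N,\ell^3)\rangle\le C\ell^6\rho^2\ln(2\ell).$$

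For $\ell\ge Cr$, average over the positions of both the dimer and the ball of radius $r$ inside the cube. This bounds the mean of $\|\mathbf 1(\mathcal N_r\ge1)b_{1/2}(y)\Psi\|^2$ over $|y|\le\ell/4$ by $Cr^3\rho^2\ln\ell$. For $|y|\le Cr$ use (5.6). The layer cake formula gives (5.8).

For small $t$, the calculation behind (5.5) shows that $\xi=D_t\Psi+O(t^{3/4}\|Q(t)\|)$. Here $D_t$ is a product of two annihilation operators, of norm at most $C/t$. Choose $t\sim s^{1/5}$ with $\|Q(t)\|\le Ct^{-1/2}$. Applying the $L^1$ bound in (4.2) to the first term and the $L^2$ bound to the second gives (5.9). ∎

## 6 The four-body problem

In this section $\chi=(\Psi,\xi)$ is a translation invariant pair on $\mathbb R^3$ with $N=2$. Let $\mathfrak D$ be the closure of the finite energy pairs with Schwartz charge in the norm

$$\|\chi\|_{\mathfrak D}=\|\psi_+(0)\Psi\|+\|\xi(0)\|+\|Q\chi\|.$$

We call $\chi$ rapidly decaying if these three vectors remain square integrable after multiplication by any polynomial. For smooth even $f$, put

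$$D[f]=\tfrac12\iint f(z-z')b^*(z)b^*(z')\Omega\,dz\,dz',\qquad f_\chi(y)=\langle\Omega,b_1(y)b_1(0)\Psi\rangle .$$

By the Leibniz rule, $AD[f]=\mathcal A\,b^*(f)\Omega$. The vector $BD[f]$ decays rapidly and depends on $f$ through a rapidly decaying kernel. Hence $\|QD[f]\|\le C\|\nabla f\|_{H^1}$ if $f$ vanishes at infinity. The proof of Lemma 4.3 shows that $D[f]\in\mathfrak D$ for $f\in H^2$. Also,

$$AD[1]=0,\qquad\|QD[1]\|^2=2(8\pi)^2\int_Ph_P^{-3}=4\pi .$$

**Lemma 6.1.** *For $\chi\in\mathfrak D$,*

$$\|\nabla f_\chi\|_{H^1}+\|\chi-D[f_\chi]\|_{\mathfrak D}\le C\|Q\chi\| .$$

*Proof.* We use Lemma 5.1 on $\mathbb R^3$. The first term is bounded because $\nabla b_1\Psi\approx0$.

Apply $b_1(0)$ to the relation $\psi_+(y)\Psi\approx\psi_-^*(\phi_y)\xi(y)$. On vectors with at most three particles, $\int\|b_1(y)Y\|^2dy\le C\|Y\|^2$, so the error is $O(\|Q\chi\|)$ in $L^2(dy)$. The commutator $[b_1(0),\psi_-^*(\phi_y)]\xi(y)$ obeys the same bound by (5.2). Thus, in this norm,

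$$\psi_+(y)b_1\Psi\approx\sqrt{8\pi}\,f_\chi(y)\psi_-^*(\phi_y)\Omega .$$

It follows that $\xi\approx\sqrt{8\pi}\,b^*(f_\chi)\Omega$, which is the charge of $D[f_\chi]$. So the charge and the energy of $\chi-D[f_\chi]$ are controlled. Its wave function is then controlled by (5.2). ∎

**Proposition 6.2.** *There are $a_{\rm dd}\in(0,2]$ and a rapidly decaying $\chi_0\in\mathfrak D$ such that, with $\hat\omega(P)=g\,e^{-P^2}/P^2$, the pair $\Upsilon=D[1-\omega]+\chi_0$ satisfies*

$$
\langle Q\Upsilon,Q\chi\rangle=0\quad(\chi\in\mathfrak D),\qquad\|Q\Upsilon\|^2=\langle Q\Upsilon,QD[1]\rangle=\inf_{\chi\in\mathfrak D}\|Q(D[1]+\chi)\|^2=\frac g2. \tag{6.1}
$$

*Proof.* A minimizing sequence is Cauchy for $\|Q\cdot\|$. By Lemma 6.1 it converges to $\Upsilon=D[1+f]+\chi_1$, with $f\in L^6$, $\nabla f\in H^1$ and $\chi_1\in\mathfrak D$. The minimizer is unique, hence rotation invariant. All statements in (6.1) except the value $g/2$ follow from the minimization.

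Test the Euler–Lagrange equation with $D[q_2*\varphi]$, where $\varphi\in C_c^\infty$ is even. By (4.3),

$$\tfrac12\int\nabla\varphi\cdot\nabla f_\Upsilon+\int\varphi\,\varrho=0 .$$

The function $\varrho$ comes from $X$ and the $B$-components. It is radial and rapidly decaying. Since $X$ vanishes for constant $\varphi$, we have $\int\varrho=\langle QD[1],Q\Upsilon\rangle$. As $f_\Upsilon-1\in L^6+L^2$, Newton's theorem gives

$$f_\Upsilon(y)=1-\frac{a_{\rm dd}}{|y|}+\text{rapidly decaying terms}\quad(|y|\to\infty),\qquad2\pi a_{\rm dd}=\|Q\Upsilon\|^2\le4\pi .$$

Suppose $Q\Upsilon=0$. Then $A(\Upsilon-D[1])=0$. In momentum space, $A_+$ is a linear combination of $e^{-sh_{p_1}}$, $e^{-sh_{q_1}}$ and $e^{-sh_{q_2}}$, and the last two coefficients are values of the charge. These exponentials are linearly independent almost everywhere, and the coefficients are locally integrable. So $\Upsilon-D[1]$ has zero charge, and $B\Upsilon=BD[1]\neq0$. This contradiction proves $a_{\rm dd}>0$.

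Put $\chi_0=\Upsilon-D[1-\omega]$. Then $f_{\chi_0}$ decays rapidly. Lemma 6.1 extends to $\chi_0$ by continuity and gives $\chi_0\in\mathfrak D$. By (4.3) and $-\Delta\omega=gq_2$, the functional

$$\chi\mapsto\langle Q\chi_0,Q\chi\rangle=-\langle QD[1-\omega],Q\chi\rangle$$

has a rapidly decaying kernel.

We now use an Agmon estimate. Let $Y$ denote the relative coordinates, and for $0<\epsilon'<\epsilon$ let

$$J=\Big(\frac{1+\epsilon^2Y^2}{1+\epsilon'^2Y^2}\Big)^m,\qquad\text{so that}\quad|\nabla J|+|\nabla^2J|\le C_m\epsilon J .$$

Testing with $J^2\chi_0$ and using Lemma 4.4 gives

$$\|Q(J\chi_0)\|^2\le C_m\|J\chi_0\|_{\mathfrak D}+C_m\epsilon\|J\chi_0\|_{\mathfrak D}^2 .$$

Also $\|f_{J\chi_0}\|_2\le C_m+C_m\epsilon\|J\chi_0\|_{\mathfrak D}$. Lemma 6.1 implies $\|\chi\|_{\mathfrak D}\le C(\|Q\chi\|+\|f_\chi\|_2)$. For small $\epsilon$, these three bounds control $\|J\chi_0\|_{\mathfrak D}$ uniformly in $\epsilon'$. Letting $\epsilon'\to0$ proves the rapid decay. ∎

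Put $F^0=-b^*(\omega)\Omega$. Only its differences occur below, and they are square integrable. The vector $Z=Q\Upsilon-\mathcal AF^0$ decays rapidly. By (4.3), Proposition 6.2 implies

$$
\mathcal T(\chi):=\langle Z,Q(0)\chi\rangle+X(F^0,\xi(0))-\frac g2\langle\Omega,b_1^2\Psi\rangle=0\qquad(\chi\in\mathfrak D), \tag{6.2}
$$

$$
\|Z\|^2+2\operatorname{Re}\langle Z,\mathcal AF^0\rangle-X'(F^0)=g_0:=\frac g2-\frac12\|\nabla\omega\|_2^2. \tag{6.3}
$$

From now on, few-body vectors such as $Z$ and $F^0$ also denote the corresponding creation operators.

## 7 Reduction to dimers

In this section and the next, $\Psi$ is a vector of the core satisfying the assumptions of Lemma 5.3.

### 7.1 Comparison fields

Fix a large $M$ and put $K=M\sqrt\rho$. Let $0\le\vartheta\le1$ be a smooth radial function of $P/\sqrt\rho$. It equals $1$ for $|P|\le(1-M^{-5})K$ and $0$ for $|P|\ge K$. Define

$$b_<=\vartheta(P)b_1,\qquad b_>=b_1-b_<,\qquad\mathsf h=\|(1-\vartheta)^{1/2}b_1\Psi\|,\qquad\mathsf y^2=\|\nabla b_<\Psi\|^2+\rho\mathsf h^2 .$$

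We need a bounded substitute for $b_<^2$. Let

$$v=\rho^{-1/2}b_<,\qquad n=v^*v,\qquad\gamma=\frac{4n}{(n+1)^2},\qquad\hat\Xi=\rho\,v^2\gamma,\qquad\Xi=\hat\Xi\Psi .$$

With $R=(n+1)^{-1}$ we have $\gamma=4R-4R^2$. Since $\|[v,v^*]\|\le C_M\sqrt\rho$, the operators $v^\#R$ and $v^2R$ are bounded. The commutators of $v^*$ with $\psi(y)$ and $b_{1/2}(y)$ have norm at most $C_M\rho$. Using $[O,R]=-R[O,n]R$ and the corresponding formula for $\nabla R$, we obtain

$$
\begin{gathered}
\|\hat\Xi\|\le C\rho,\qquad\|[\psi(y),\hat\Xi]\|+\|[b_{1/2}(y),\hat\Xi]\|\le C_M\rho^2,\\
\mathsf n(\Xi)\le C\rho^{3/2},\qquad\|\nabla\Xi\|\le C_M(\sqrt\rho\,\mathsf y+\rho^{7/4}).
\end{gathered}\tag{7.1}
$$

For $t\ge0$ let $\hat k_t=(1-\vartheta)e^{-(t+1)\varepsilon}$ and $G_t=b^*(k_t)\Xi$. By (4.1) and (7.1),

$$
\sup_y\|b(k_{t,y})\Xi\|\le e^{-tK^2/8}(C\rho\mathsf h+C_M\rho^2),\qquad\|G_t\|\le e^{-tK^2/8}\big(C\rho\langle t\rangle^{-3/4}+C\rho\mathsf h+C_M\rho^2\big). \tag{7.2}
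$$

With an absolute constant $C_0$ to be fixed in Section 8, put

$$F=\kappa(P)\,b\Psi+F_1,\qquad\kappa=\vartheta+C_0\rho\,\frac{(1-\vartheta)e^{-2\varepsilon}}{P^2},\qquad F_1=-g\int_0^\infty q_{t+1}*G_t\,dt .$$

We use three lengths, where $\delta>0$ is small and fixed:

$$r=\rho^{-\delta^2},\qquad r_1=\rho^{-\delta},\qquad\ell=\rho^{-2/5}.$$

A kernel decaying rapidly on scale one can be cut off at a fraction of $r$, at a cost smaller than any power of $\rho$. We do this without comment. In factors $r^C$ and $r_1^C$, the exponent is absolute, and logarithms and $M$-dependent constants are absorbed. Finally, let

$$\Phi=\mathbf 1(\mathcal N_{r_1}=0)\,\Xi,\qquad Y=\mathcal AF+Z\Phi,\qquad\mathsf x=\|Q-Y\| .$$

A quantity is *negligible* if it is at most $C_M\rho^{\delta'}(\rho^{5/2}+\mathsf x^2+\mathsf y^2)$ for some $\delta'>0$.

### 7.2 The effective energy

**Proposition 7.1.** *Up to a negligible error,*

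$$
\|Q\|^2=\mathsf x^2+\operatorname{Re}\langle\nabla F,\nabla b\Psi\rangle-\tfrac12\|\nabla F\|^2+g\operatorname{Re}\langle\Xi,b_1^2\Psi\rangle-g_0\|\Xi\|^2. \tag{7.3}
$$

*Proof.* We must evaluate $2\operatorname{Re}\langle Y,Q\rangle-\|Y\|^2$. Put $\mathsf z=\mathsf x+\mathsf y+\rho^{9/8}$. Let $\Pi$ project onto the configurations with $\mathcal N_{r_1}\ge3$ or $\mathcal N_\ell\ge\rho^{-1/2}$.

*Step 1: crowded configurations.* We have

$$
\nabla\tilde F_1(z)=-g\int_0^\infty\!\!\int\nabla q_{t+1/2}(z-y)\,G_t(y)\,dy\,dt,\qquad\|\nabla q_{t+1/2}\|_1\le C\langle t\rangle^{-1/2}. \tag{7.4}
$$

Use (7.2) for $t\ge\rho^{-1/2}$, and (4.1) with (7.1) for smaller $t$. The term $\kappa b\Psi$ contributes at most $C\mathsf y$. Hence, for any radius $d$,

$$\|\mathbf 1(\mathcal N_d\ge j+2)\nabla\tilde F(z)\|\le C_M\Big(\mathsf y+\rho^{9/8}+\sup_y\|\mathbf 1(\mathcal N_d\ge j)\Xi(y)\|\Big).$$

By Markov's inequality, the last norm is at most $C(d^3\rho^3/j)^{1/2}$. This is below $\rho^{9/8}$ both for $d\sim r_1$, $j=1$ and for $d\sim\ell$, $j\sim\rho^{-1/2}$. In both cases the projections of $A$ and $B$ in (5.7) are therefore $O(\mathsf z)$. We conclude that

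$$
\|\mathbf 1(\mathcal N_r\ge1)\Pi\xi\|+\|\mathbf 1(\mathcal N_r\ge2,\mathcal N_{r_1}\ge4)\psi_\sigma\Psi\|+\|\mathbf 1(\mathcal N_r\ge3,\mathcal N_{r_1}\ge5)\Psi\|\le r^C\mathsf z. \tag{7.5}
$$

The same holds if the radii are multiplied by constants.

*Step 2: the local form of $F$.* For $|z|\le r$ let

$$E=\mathbf 1(\mathcal N_r\ge1)\big(\nabla\tilde F(z)-\nabla\tilde F^0(z)\Phi\big).$$

We claim that

$$
\|E\|\le r_1^C\rho^{3/2},\qquad\|(1-\Pi)E\|\le r^C\big(r_1^{-1/4}\rho^{3/2}+\rho^{1/3}\mathsf y\big). \tag{7.6}
$$

We first note a counting bound. For any vector $\Theta$ and any cube $U$ of side $\ell/4$,

$$
\frac1{|U|}\int_U\|\mathbf 1(\mathcal N_r\ge1)(1-\Pi)\Theta(y)\|^2dy\le Cr^3\ell^{-3}\rho^{-1/2}\|\Theta\|^2=Cr^3\rho^{7/10}\|\Theta\|^2. \tag{7.7}
$$

To see this, translate the projections instead of $\Theta$. For each configuration, the set of contributing $y\in U$ has measure at most $Cr^3\rho^{-1/2}$.

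Consider the term $\kappa b\Psi$. The kernel of $P\kappa(P)$ has a decreasing majorant of integral $O(\sqrt\rho)$, so (5.8) gives the first bound in (7.6). For the second, split smoothly at $|P|=1/\ell$. The lower part is treated with (7.7). The upper part has a majorant of integral $O(\rho\ell)$, and contributes $r^C\rho^2\ell=r^C\rho^{8/5}$ by (5.8).

Now consider (7.4). The field $\nabla\tilde F^0$ has the same representation with $G_t$ replaced by $b^*(q_{t+1})$. Split $b^*=b^*_{\rm in}+b^*_{\rm out}$, according to whether or not a particle is created in the ball of radius $r$. Then

$$\mathbf 1(\mathcal N_r\ge1)G_t(y)=b^*_{\rm in}(k_{t,y})\Xi(y)+b^*_{\rm out}(k_{t,y})\mathbf 1(\mathcal N_r\ge1)\Xi(y).$$

In the first term we use $\|k_t\|_\infty\le C\langle t\rangle^{-3/2}$ and $\|k_t-q_{t+1}\|_\infty\le CK^3$. After integration, replacing $k_t$ by $q_{t+1}$ costs $r^C\rho^2$, and replacing $\Xi(y)$ by $\Phi$ costs $r_1^C\rho^{3/2}$. On the range of $1-\Pi$, only the part of $\Xi(y)$ with $\mathcal N_{r_1}=0$ contributes. There the second replacement costs just $r^C\|\nabla\Xi\|$.

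In the second term we use (4.1). The part containing $\|k_t\|_2$ is at most $r^C\langle t\rangle^{-3/4}\rho^{3/2}$. In the other part we commute $b(k_{t,y})$ through $\hat\Xi$. By (7.1),

$$\|\mathbf 1(\mathcal N_r\ge1)\hat\Xi(y)\Theta\|\le C\rho\|\mathbf 1(\mathcal N_r\ge1)\Theta\|+r^C\rho^2\|\Theta\|,$$

so (5.8) applies. The resulting $t$-integrand in (7.4) is at most

$$r^C\big(\langle t\rangle^{-5/4}\rho^{3/2}+\langle t\rangle^{-1/2}e^{-tK^2/8}\rho^2\big).$$

This proves the first bound in (7.6). It also proves the second for the range $r_1\le t\le\ell^2$.

For $t\le r_1$, the operator $b^*_{\rm out}(q_{t+1,y})$ creates two more particles within distance $r_1$, so $1-\Pi$ removes its contribution. The remainder $k_t-q_{t+1}$ has $L^2$ norm $O(K^{3/2})$ and contributes at most $r_1^C\rho^2$. For $t\ge\ell^2$ we apply (7.7) and (7.2) directly to $G_t$, which gives $r^C\rho^{7/20}(\rho\ell^{-1/2}+\mathsf y)$. The corresponding part of $F^0\Phi$ gives $r^C\rho\ell^{-2}$. This proves (7.6).

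It follows from (7.6) that $\langle E,\Theta\rangle$ is negligible whenever $\|\Theta\|\le r^C\rho$ and $\|\Pi\Theta\|\le r^C\mathsf z$. We can therefore replace $F$ by $F^0\Phi$ in $X'(F)$ and in $\langle Z\Phi,\mathcal AF\rangle$.

The same replacement is allowed in $X(F,\xi)$, by (5.6) and (7.5). There $\|u_s\|_2\|\alpha\|_2\le C/s$, so the integral over $s\ge\rho^{100}$ costs a logarithm. Smaller $s$ contribute negligibly by (5.9).

*Step 3: the center of mass.* Let $\Theta$ be a vector with $\mathcal N_{4r}\Theta=0$. Taking partial inner products of $(\Psi,\xi)$ with $\Theta$ defines a four-body pair $\chi_\Theta$ in the ball of radius $4r$. Its charge is smooth. Away from the boundary, $Q\chi_\Theta$ is the partial inner product of $Q$ with $\Theta$.

By (5.6), the local norms of $\chi_\Theta$ and $Q\chi_\Theta$ are at most $r^C\rho\|\Theta\|$. If in addition $\mathcal N_{2r_1}\ge1$ on $\Theta$, Step 1 improves this to $r^C\mathsf z\|\Theta\|$.

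Apply this to $\Theta=\Phi(x)-\Phi$ with $|x|\le r$, split according to whether $\mathcal N_{2r_1}=0$. The local norms of $\tau_x\chi_\Phi-\chi_\Phi$ are then at most

$$r^C\rho\|\nabla\Xi\|+r_1^C\rho^{3/2}\mathsf z,$$

which is negligible.

Let $J$ be the product of a bump function of integral one in the center of mass and a smooth cutoff at distance $r$ in the relative coordinates. Then $\tilde\chi=\int\tau_x(J\chi_\Phi)\,dx$ belongs to $\mathfrak D$. By Lemma 4.4, it differs negligibly from $\chi_\Phi$ near the origin. The functional $\mathcal T$, averaged over unit translations, is continuous in these local norms, and the averaging changes $\mathcal T(\chi_\Phi)$ negligibly. So (6.2) shows that $\mathcal T(\chi_\Phi)$ is negligible. In other words, up to a negligible error,

$$\langle Z\Phi,Q\rangle+X(F^0\Phi,\xi)=\tfrac g2\langle\Phi,b_1^2\Psi\rangle .$$

*Step 4: conclusion.* By (4.3), (6.3) and Steps 2 and 3, we have (7.3) with $\Phi$ in place of $\Xi$. Now $\|\Xi\|^2-\|\Phi\|^2\le Cr_1^3\rho^3$. The vector $b_1^*(\Xi-\Phi)$ has norm at most $r_1^C\rho^{3/2}$, and on it $\mathcal N_r\ge2$ and $\mathcal N_{r_1}\ge3$. Its inner product with $b_1\Psi$ is thus negligible by (7.5). ∎

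## 8 The lower bound

In this section, $C$ does not depend on $M$. The symbols $O$ and $o$ refer to $\rho\to0$ at fixed $M$.

### 8.1 High momenta

We first express the density through dimers. Let $\xi'=8\pi\psi_-(\phi)\psi_+\Psi$. By (5.2),

$$O(\rho^2)=\|\psi_+\Psi-\psi_-^*(\phi)\xi'\|^2=\frac N{L^3}-\frac{\|\xi'\|^2}{8\pi}-\|\psi_-(\phi)\xi'\|^2,$$

and the last term is $O(\rho^2)$. The difference $\xi'/\sqrt{8\pi}-b_1\Psi$ has norm $O(\rho)$. Its pair kernel vanishes at $P=0$, so for $|P|\le1$ it is also the divergence of a vector of norm $O(\sqrt\rho)$. Pairing it with $b_>\Psi$ and $b_<\Psi$ respectively, we obtain

$$
N/L^3\le\|b_<\Psi\|^2+2\mathsf h^2+C(\rho^2+\sqrt\rho\,\mathsf y). \tag{8.1}
$$

For $M^2\ge2C_0$ we have $0\le\kappa\le1$, so $2\kappa-\kappa^2\ge\kappa$. The two terms containing $F$ in (7.3) are therefore at least

$$\tfrac12\|\nabla b_<\Psi\|^2+\tfrac12C_0\rho\mathsf h^2+\operatorname{Re}\langle\nabla F_1,(1-\kappa)\nabla b\Psi\rangle-\tfrac12\|\nabla F_1\|^2 .$$

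The field $F_1$ was chosen so that

$$\langle\nabla F_1,(1-\vartheta)\nabla b\Psi\rangle=g\int_0^\infty\partial_t\langle\Xi,b(k_t)^2\Psi\rangle\,dt=-g\langle\Xi,b_>^2\Psi\rangle .$$

By (7.2), the contribution of $\kappa-\vartheta$ is bounded by $C_0\rho\mathsf h\,(C\rho K^{-1/2}+CM^{-2}\mathsf h+C_M\rho)$.

Schwarz's inequality in $t$ gives $\|\nabla F_1\|^2\le g^2\int\|q_1*G_t\|^2dt$. In $q_1*G_t$ we replace $\Xi(y)$ by $\Xi$, and then use (4.1) and (7.2). Up to a negligible error,

$$\|\nabla F_1\|^2\le g^2\|\Xi\|^2\int_P\frac{(1-\vartheta)^2e^{-4\varepsilon}}{P^2}+C\rho\mathsf h^2+C\rho^3/K .$$

The mixed term in $b_1^2=(b_<+b_>)^2$ satisfies

$$2g|\langle\Xi,b_<b_>\Psi\rangle|\le\rho\mathsf h^2+C\rho^{-1}\|(1-\vartheta)^{1/2}b_<^*\Xi\|^2 .$$

Choose first $C_0$ and then $M$ large, so that all multiples of $\rho\mathsf h^2$ are absorbed. Since $\|\nabla\omega\|_2^2=g^2\int_Pe^{-4\varepsilon}/P^2$ and $1-(1-\vartheta)^2\ge\vartheta^2$, we arrive at

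$$
\begin{aligned}
\frac{\mathcal K-\mu N}{L^3}\ge{}&\frac{1-o(1)}2\|\nabla b_<\Psi\|^2+g\operatorname{Re}\langle\Xi,b_<^2\Psi\rangle-\frac g2\|\Xi\|^2-\mu\|b_<\Psi\|^2\\
&+\frac{g^2}2\|\Xi\|^2\int_P\frac{\vartheta^2}{P^2}-\frac C\rho\|(1-\vartheta)^{1/2}b_<^*\Xi\|^2-\Big(\frac CM+o(1)\Big)\rho^{5/2}.
\end{aligned}\tag{8.2}
$$

### 8.2 Low momenta

We now measure lengths in units of $\rho^{-1/2}$, divide (8.2) by $\rho^2$, and write $\hbar=\sqrt\rho$. Then

$$[v(x),v^*(y)]=\hbar\big(d(x-y)-\tilde\Gamma(x,y)\big),\qquad\hat d=\vartheta^2(1+O(\rho)).$$

The operators $\tilde\Gamma$ and their derivatives are bounded. By (4.1), they tend to zero on bounded vectors $\Theta$ with $\mathsf n(\Theta)\to0$.

Call an operator *regular* if it is a polynomial in $(n(x)-z)^{-1}$, $v^\#(x)(n(x)-z)^{-1}$ and their adjoints, with $z\notin[0,\infty)$. Regular operators are bounded. By the resolvent formula, their commutators with each other and with $v^\#$, $\nabla v^\#$ are $O(\hbar)$ in norm. As in (7.1), $\mathsf n(O\Psi)\to0$ for regular $O$.

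*The potential.* Since $v^{*2}v^2=n^2-v^*[v,v^*]v$, the second to fourth terms in (8.2) become

$$
-\frac g2+\frac g2\langle V(n)\rangle-g\operatorname{Re}\langle v\gamma\Psi,[v,v^*]v\Psi\rangle+\frac g2\langle v\gamma\Psi,[v,v^*]v\gamma\Psi\rangle, \tag{8.3}
$$

where

$$V(n)=(n-1)^2\Big(1-\frac{n^2(n-1)^2}{(n+1)^4}\Big)\ge\max\Big\{\frac{(n-1)^2}{1+(n-1)^2},\ \frac{(n-1)^2}{C(n+1)}\Big\}.$$

The last two terms in (8.3) are $O(\hbar)$, since $\langle n\rangle\le C$.

*The mixed term.* We have $v^*v^2\gamma=U+O(\hbar)$ with $U=4v(1-R)^2$. Also

$$\nabla U=O_1\nabla v+O_2\nabla v^*+O(\hbar),$$

with regular $O_j$ of norm at most $C$. The mixed term in (8.2) is thus bounded by $C\|m^{1/2}\nabla U\Psi\|^2+O(\hbar^2)$, where $m=(1-\vartheta)/P^2\le2M^{-2}$.

We may assume that the left side of (8.2), divided by $\rho^2$, is at most $-g/2+e_*\hbar$. Otherwise there is nothing to prove. Since $\|\nabla v^*\Psi\|^2\le\|\nabla v\Psi\|^2+O(\hbar)$, we then have

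$$
\|\nabla v^\#\Psi\|^2+\langle V(n)\rangle=O(\hbar). \tag{8.4}
$$

Hence $\|\Xi\|/\rho\to1$ and $\langle v^*(0)v(x)\rangle\to1$. The last two terms in (8.3) are at least $-\frac g2\hbar\int_P\vartheta^2-o(\hbar)$.

We now improve the bound on the mixed term. Let $T=O_2\nabla v^*$. By (8.4),

$$\langle[T^*(0),T(x)]\rangle=-\hbar\|O_2\Psi\|^2\Delta d(x)+o(\hbar).$$

The error is $O(\hbar)$ uniformly in $x$, and the kernel of $m$ is integrable. Therefore

$$\|m^{1/2}T\Psi\|^2\le\|m^{1/2}T^*\Psi\|^2+C\hbar\int_P(1-\vartheta)\vartheta^2+o(\hbar).$$

The last integral is at most $CM^{-2}$, by the choice of $\vartheta$. So the mixed term is at most $CM^{-2}(\|\nabla v\Psi\|^2+\hbar)+o(\hbar)$.

*Density and phase.* For $\lambda\ge1$ put $G=(1+i\lambda(n-1))^{-1}$ and

$$\mathsf s=\tfrac14(n-1)(G+G^*),\qquad\mathsf j=\tfrac12\big(Gv^*\nabla v\,G+G^*v^*\nabla v\,G^*\big).$$

These operators satisfy

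$$\mathsf j+\mathsf j^*=2\nabla\mathsf s,\qquad4\mathsf s^2\le V(n),\qquad\|\mathsf j\Psi\|^2\le(1+\lambda^{-1})\|\nabla v\Psi\|^2+o(\hbar).$$

We have $G\Psi-\Psi\to0$ and $\mathsf s\Psi\to0$. So in $\langle[\mathsf j,\mathsf s]\rangle$, only the commutator of $\nabla v$ with $n$ contributes at order $\hbar$:

$$\langle[\mathsf j(x),\mathsf s(y)]\rangle=\tfrac\hbar2\nabla d(x-y)+o(\hbar).$$

Let $\zeta\in C_c^\infty(\mathbb R^3)$ be real and even. Expanding $\|(\mathsf j+\nabla\zeta(P)\mathsf s)\Psi\|^2\ge0$ gives

$$\|\mathsf j\Psi\|^2+\big\langle\mathsf s\Psi,P^2(2\zeta+\zeta^2)\mathsf s\Psi\big\rangle\ge\frac\hbar2\int_PP^2\zeta\vartheta^2-o(\hbar).$$

For $\tau>0$, let $\zeta$ increase to $\sqrt{1+4g/(\tau P^2)}-1$, and let $\lambda\to\infty$. We find

$$\frac\tau2\|\nabla v\Psi\|^2+\frac g2\langle V(n)\rangle\ge\frac\hbar2\int_P\Big(\sqrt{\tau^2\varepsilon^2+2g\tau\varepsilon}-\tau\varepsilon\Big)\vartheta^2-o(\hbar).$$

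We insert this in (8.2) with $\tau=1-CM^{-2}$. Replacing $\tau$ by $1$ changes the integral by at most $C/M$. The terms of order $\hbar$ then add up to (2.2) with an extra factor $\vartheta^2$ in the integrand. Letting $M\to\infty$ gives

$$
\frac{E(N,L)+2N-\mu N}{L^3}\ge-\frac g2\rho^2+e_*\rho^{5/2}-o(\rho^{5/2}) \tag{8.5}
$$

for all $N$, once $L$ is large. Here we used that the infimum may be taken over invariant vectors, and that those with $\mathcal K>2\mu N$ satisfy the bound trivially. Since (8.5) is affine in $N$, it passes to the convex envelope. This is the lower bound in Theorem 2.1.

## 9 The upper bound

### 9.1 The trial state

Fix $\epsilon>0$. By (6.1), we can choose a four-particle creation operator $\chi'$ such that

$$Z'=Q\Big(D[1]+\int\chi'(z)\,dz\Big)\quad\text{satisfies}\quad\|Z'\|^2\le\frac g2+\epsilon,\qquad\langle Q\Upsilon,Z'\rangle=\frac g2 .$$

By density, we take $\chi'$ to be a finite sum of terms $b^*\psi_+^*\psi_-^*$ and $\psi_+^*\psi_-^*\psi_+^*\psi_-^*$, whose test functions have Fourier transforms in $C_c^\infty$.

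With $\mu'=(1+\epsilon)\mu$, let

$$\hat\nu(P)=\frac{e^{-P^2}}\mu\Big(\varepsilon+\mu'-\sqrt{(\varepsilon+\mu')^2-\mu^2}\Big).$$

The bracket is a power series in $\mu/(\varepsilon+\mu')$ with nonnegative coefficients. So $\nu\ge0$, and $\|\nu\|_1=\hat\nu(0)<1$ is independent of $\rho$. The function $\nu$ decays exponentially on the scale $\rho^{-1/2}$, and

$$\|\nu\|_2\le C\rho^{3/4},\qquad\|\nu\|_\infty+\|\nabla\nu\|_2\le C\rho,\qquad\|\nabla\nu\|_1\le C\sqrt\rho .$$

We write $Y\lesssim\rho^\beta$ if $\|Y\|\le C_\delta\rho^{\beta-\delta}$ for every $\delta>0$. Near the origin,

$$\nu(y)-\rho\omega(y)-\nu_0\lesssim\rho^2\langle y\rangle,\qquad\nu_0=\int_P(\hat\nu-\rho\hat\omega)=O(\rho^{3/2}).$$

Put $c=b-\sqrt\rho$ and $\eta=-\nu*c^*$. The trial state $\Psi$ is the normalization of $e^S\Omega$, where

$$S=\sqrt\rho\int b^*(z)\,dz-\frac12\iint\nu(z-z')c^*(z)c^*(z')\,dz\,dz'+\rho\chi_0+2\sqrt\rho\int\chi'(z)\eta(z)\,dz .$$

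It is invariant, and each of its components lies in $\mathcal D$ by Lemma 4.3. Let $\partial$ be one of $\psi(y)$, $A$, or the map to the charge. Then $\partial\Psi=(\partial S)\Psi$, with

$$
\partial S=\int\partial b^*(z)\big(\sqrt\rho+\eta(z)+\eta_1(z)\big)dz+\rho\,\partial\chi_0+2\sqrt\rho\int\partial\chi'(z)\,\eta(z)\,dz,\qquad\eta_1=-2\sqrt\rho\,\nu*\chi'. \tag{9.1}
$$

Part of the Gaussian factor in $\hat\nu$ can be moved onto $b^*$, so all these integrals have rapidly decaying $L^2$ kernels.

### 9.2 Correlations

**Lemma 9.1.** *For small $\rho$, the series $e^S\Omega$ converges. For every $k$ and $\sigma$, the $L^2$ norm of $\psi_\sigma(y_1)\cdots\psi_\sigma(y_k)\Psi$ over any product of unit cubes is $\lesssim\rho^{k/2}$.*

*Proof.* If $T$ creates at most three particles with a rapidly decaying $L^2$ kernel, then

$$
\|T\Theta\|^2\le C_T\Big(\|\Theta\|^2+\sum_\sigma\int\langle y\rangle^{-4}\|\psi_\sigma(y)\Theta\|^2dy\Big). \tag{9.2}
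$$

For two particles this follows as in (4.1). For three we bound $T^*T$ by the anticommutator $\{T^*,T\}$, as in [10]. Normal ordering gives a constant, a nonpositive one-body term, and $\sum_\sigma\int T_yT_y^*\,dy$ with $T_y=\psi_\sigma(y)T$. Schwarz's inequality then gives (9.2).

First truncate the series in the particle number. Let $m_k$ be the supremum of the norms in the lemma, with arbitrary spins allowed. Split one annihilation operator at a large fixed momentum, beyond the supports of the test functions in $\chi'$. The low part is a bounded operator.

For the high part, use (9.1) and anticommute the other annihilation operators to the right. Each resulting term has at most one unbounded factor, to which (9.2) applies. The coefficient of $m_{k+1}$ is small, because it contains either $\sqrt\rho$ or the high momentum part of $\phi$. Thus

$$m_{k+1}\le C_k\max_{j\le k}m_j+\tfrac12m_{k+1}.$$

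The truncation only decreases the terms on the right. So $m_k\le C_k$. In particular, the mean particle number is bounded uniformly in the truncation, and the series converges by Markov's inequality.

All moments of local particle numbers are now bounded. Hence operators with rapidly decaying $L^2$ kernels can be treated as having norm $\lesssim1$, with errors smaller than any power of $\rho$.

Now let $m_k$ refer to one fixed spin, and use (9.1) without splitting. The only coefficient of $m_{k+1}$ that is not $o(1)$ comes from $\sqrt{8\pi}\,\psi^*(\phi_y)b^*(\nu_y)$. Since $\sqrt{8\pi}\|\phi\|_2=1$ and $\|\nabla\nu\|_1\to0$, this coefficient is $\|\nu\|_1+o(1)<1$. Each contraction with $\eta$ or $\eta_1$ gives a factor $\|\nu\|_\infty$. Therefore

$$m_{k+1}\lesssim\sqrt\rho\,m_k+\rho\,m_{k-1}+\rho^{3/2}m_{k-2},$$

and the lemma follows by induction. ∎

By Lemma 9.1, we have $\mathcal N_d\lesssim1+\rho d^3$ for all $d$, outside an event whose probability is smaller than any power of $\rho$. On polynomials applied to $\Psi$, we may therefore use the operator bounds $\eta^\#\lesssim\sqrt\rho$ and $\nabla\eta^\#\lesssim\rho$.

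The commutator $[\chi'(z)^*,\chi'(z')]$ decays rapidly in $z-z'$, and $\chi'^*\Psi\lesssim\rho$. It follows that

$$
(k*\chi')\Psi\lesssim\|k\|_2+\rho\|k\|_1,\qquad\text{so}\qquad\eta_1\Psi\lesssim\rho^{5/4},\quad\nabla\eta_1\Psi\lesssim\rho^{3/2}. \tag{9.3}
$$

In the next lemma, $k$ and $k'$ are real. They are convolutions of $q_{1/2}$ with functions whose $L^1$ norms are denoted by $|k|$ and $|k'|$.

**Lemma 9.2.** *We have $c(k)\Psi\lesssim\rho^{3/4}|k|$, $\langle\eta\rangle\lesssim\rho$ and $\eta^2\Psi\lesssim\rho^{3/2}$. Moreover,*

$$
\langle c^*(k)\Psi,c^*(k')\Psi\rangle-\int_P\frac{\overline{\hat k}\,\hat k'}{1-\hat\nu^2}\lesssim\rho^{7/4}|k||k'|+\rho\|k\|_2\|k'\|_2. \tag{9.4}
$$

*Proof.* Apply the two annihilation operators in $b(k)$ to $e^S\Omega$. If both act on the same $b^*$, we obtain $\int k\,(\sqrt\rho+\eta+\eta_1)\Psi$. Every other term contains two factors $\partial S\lesssim\sqrt\rho$, or has a coefficient $\lesssim\rho$. Thus

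$$
c(k)\Psi+c^*(\nu*k)\Psi\lesssim\rho|k|. \tag{9.5}
$$

Alternate (9.5) with the commutation relation for $b$, using (4.1) to bound $\Gamma$. The iteration converges geometrically, because $\|\nu\|_1<1$ and $\|\nu*k\|_2\le C\rho^{3/4}|k|$. This proves the bounds on $c(k)\Psi$ and $\langle\eta\rangle$, as well as (9.4).

Applying $c(\nu)\lesssim\sqrt\rho$ to (9.5) and commuting gives

$$\|c(k)c(\nu)\Psi\|-\|c(\nu*k)c(\nu)\Psi\|\le C_\delta\rho^{3/2-\delta}|k| .$$

Iteration yields $c(\nu)^2\Psi\lesssim\rho^{3/2}$. The bound on $\eta^2\Psi$ follows from (4.1). ∎

### 9.3 The energy

Let $r_2=\rho^{-1/10}$. Split $\nabla\nu$ by a smooth radial cutoff at $r_2$ into a near part and a far part. By Lemma 9.2 and (9.3),

$$
(\nabla\eta)^\#_{\rm far}\Psi\lesssim\rho\,r_2^{-1/2},\qquad(\nabla\eta_1)_{\rm far}\Psi\lesssim\rho^{3/2}r_2^{-1/2}. \tag{9.6}
$$

In the near part we may replace $\nabla\nu$ by $\rho\nabla\omega$.

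We use (9.1) for $A$ and for the charge, and obtain $B$ by applying $\psi(u_s)$ to the charge. With $Z_0=QD[1]$, the result is

$$
Q=\mathcal A\eta\Psi+\rho Z\Psi+2\sqrt\rho\,Z'\eta\Psi+Z_0(\eta^2-\nu_0)\Psi+\mathsf r,\qquad\mathsf r\lesssim\rho^{3/2}. \tag{9.7}
$$

The remainder $\mathsf r$ comes from $\eta_1$, from the differences $\eta(z)-\eta(0)$, and from the remaining products and contractions in $B$. Up to $o(\rho^{3/2})$, it has the form $\rho^{3/2}T\Psi$. Here $T$ creates five particles in the $A$-components and three in the $B$-components, all within distance $2r_2$. The terms of order $\rho$ create three particles and one particle, respectively.

To compute inner products, let $T_1$ and $T_2$ create particles within distance $2r_2$, with kernels bounded in $L^2$. Write $\Theta^\circ=\mathbf 1(\mathcal N_{2r_2}\ge1)\Theta$. Counting the particles in this ball gives

$$
\langle T_1\Theta_1,T_2\Theta_2\rangle-\langle T_1\Omega,T_2\Omega\rangle\langle\Theta_1,\Theta_2\rangle\lesssim
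\begin{cases}\|\Theta_1^\circ\|\|\Theta_2^\circ\|&\text{if they create equally many particles,}\\ \|\Theta_1^\circ\|\|\Theta_2\|&\text{if }T_2\text{ creates more.}\end{cases}\tag{9.8}
$$

We have $\Psi^\circ\lesssim r_2^{3/2}\sqrt\rho$ and $(\eta\Psi)^\circ\lesssim r_2^{3/2}\rho$. For kernels that decay rapidly on scale one, the factors $r_2^{3/2}$ can be dropped.

By (9.6) and (9.8), the remainder $\mathsf r$ contributes $o(\rho^{5/2})$ to $\|Q\|^2$. For $\|\mathcal A\eta\Psi\|^2$ we use (4.3).

In $X'$ and in the cross terms, the far part of $\nabla\eta$ commutes with all operators localized on scale one. We let its adjoint act on the other side. The remaining operators then differ by two particles, so (9.6) and the second case of (9.8) give $o(\rho^{5/2})$. All near parts are evaluated by (9.8).

Using (6.3) and $\langle Q\Upsilon,Z'\rangle=\langle Q\Upsilon,Z_0\rangle=g/2$, we obtain

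$$\|Q\|^2=\tfrac12\|\nabla\eta\Psi\|^2+g_0\rho^2+\mu\operatorname{Re}\langle2\sqrt\rho\,\eta+\eta^2-\nu_0\rangle+4\rho\|Z'\|^2\|\eta\Psi\|^2+o(\rho^{5/2}).$$

The same estimates applied to $\|\psi_+\Psi\|^2$ give

$$
\langle N\rangle/L^3=\rho+2\sqrt\rho\operatorname{Re}\langle\eta\rangle+\|\eta\Psi\|^2+o(\rho^{3/2}). \tag{9.9}
$$

The terms linear in $\eta$ cancel in $\mathcal K-\mu\langle N\rangle$. By (9.4) and (9.5), up to errors $o(\rho^{3/2})$,

$$\|\eta\Psi\|^2=\int_P\frac{\hat\nu^2}{1-\hat\nu^2},\qquad\langle\eta^2\rangle=-\int_P\frac{\hat\nu^3}{1-\hat\nu^2}.$$

Likewise $\|\nabla\eta\Psi\|^2=\int_PP^2\hat\nu^2/(1-\hat\nu^2)+o(\rho^{5/2})$. Hence

$$
\frac{\mathcal K-\mu\langle N\rangle}{L^3}\le-\frac g2\rho^2+\int_P\Big(\frac{(\varepsilon+\mu+4\epsilon\rho)\hat\nu^2-\mu\hat\nu}{1-\hat\nu^2}+\mu\rho\hat\omega-\varepsilon\rho^2\hat\omega^2\Big)+o(\rho^{5/2}).
$$

For $P^2\ge\rho$ the integrand is $O(\rho^3/P^4)$. We rescale $P$ by $\sqrt\rho$ and use dominated convergence, first as $\rho\to0$ and then as $\epsilon\to0$. The integral, divided by $\rho^{5/2}$, tends to $e_*$ of (2.2).

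It remains to adjust the density. By (9.9), the trial state has mean density $\rho'$ with $\rho'-\rho\lesssim\rho^{3/2}$. Since $\mu\rho'-\frac g2\rho^2\le\frac g2\rho'^2$, we have shown that

$$e(\rho',L)+2\rho'\le\frac g2\rho'^2+(e_*+o(1))\rho^{5/2},$$

where $o(1)$ refers to $\rho\to0$ followed by $\epsilon\to0$. Apply this with $\rho(1\pm\rho^{1/3})$ in place of $\rho$. The two resulting densities lie on either side of $\rho$. By convexity of $e(\cdot,L)$, the same bound holds at $\rho$, with an additional error $O(\rho^{8/3})$. Together with (8.5), this proves Theorem 2.1. ∎

## References

1. S. Albeverio, R. Høegh-Krohn, L. Streit, *Energy forms, Hamiltonians, and distorted Brownian paths*, J. Math. Phys. 18 (1977), 907.
2. G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, *Lee–Huang–Yang energy for dilute Bose gases: an upper bound for general potentials*, arXiv:2609.25314.
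3. N. N. Bogoliubov, D. N. Zubarev, *The wave function of the lowest state of a system of interacting Bose particles*, Sov. Phys. JETP 1 (1955), 83.
4. G. Bräunlich, C. Hainzl, R. Seiringer, *Bogolubov–Hartree–Fock theory for strongly interacting fermions in the low density limit*, arXiv:1511.08047.
5. M. Correggi, G. Dell'Antonio, D. Finco, A. Michelangeli, A. Teta, *Stability for a system of N fermions plus a different particle with zero-range interactions*, Rev. Math. Phys. 24 (2012), 1250017.
6. G. Dell'Antonio, R. Figari, A. Teta, *Hamiltonians for systems of N particles interacting through point interactions*, Ann. Inst. H. Poincaré Phys. Théor. 60 (1994), 253. The underlying boundary condition goes back to [20].
7. F. J. Dyson, *Ground-state energy of a hard-sphere gas*, Phys. Rev. 106 (1957), 20.
8. D. Finco, A. Teta, *Quadratic forms for the fermionic unitary gas model*, Rep. Math. Phys. 69 (2012), 131.
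9. S. Fournais, J. P. Solovej, *The energy of dilute Bose gases*, Ann. of Math. 192 (2020), 893; part II, Invent. Math. 232 (2023), 863.
10. E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer, *The Huang–Yang conjecture for the low-density Fermi gas*, arXiv:2505.22340.
11. Y. Goto, *Stability and thermodynamic limit of N+M fermion systems with point interactions*, arXiv:2612.22150.
12. C. Hainzl, R. Seiringer, *Low density limit of BCS theory and Bose–Einstein condensation of fermion pairs*, Lett. Math. Phys. 100 (2012), 119.
13. T. D. Lee, K. Huang, C. N. Yang, *Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties*, Phys. Rev. 106 (1957), 1135.
14. X. Leyronas, R. Combescot, *Superfluid equation of state of dilute composite bosons*, Phys. Rev. Lett. 99 (2007), 170402.
15. E. H. Lieb, J. Yngvason, *Ground state energy of the low density Bose gas*, Phys. Rev. Lett. 80 (1998), 2504.
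16. T. Moser, R. Seiringer, *Triviality of a model of particles with point interactions in the thermodynamic limit*, arXiv:1605.07386.
17. T. Moser, R. Seiringer, *Stability of a fermionic N+1 particle system with point interactions*, Commun. Math. Phys. 356 (2017), 329; *Stability of the 2+2 fermionic system with point interactions*, arXiv:1801.07925.
18. N. Navon, S. Nascimbène, F. Chevy, C. Salomon, *The equation of state of a low-temperature Fermi gas with tunable interactions*, Science 328 (2010), 729.
19. D. S. Petrov, C. Salomon, G. V. Shlyapnikov, *Weakly bound dimers of fermionic atoms*, Phys. Rev. Lett. 93 (2004), 090404.
20. G. V. Skornyakov, K. A. Ter-Martirosyan, *Three body problem for short range forces. I*, Sov. Phys. JETP 4 (1957), 648.
21. M. Vernooij, M. Wirth, *Derivations and KMS-symmetric quantum Markov semigroups*, Commun. Math. Phys. 403 (2023), 381.
22. H.-T. Yau, J. Yin, *The second order upper bound for the ground energy of a Bose gas*, J. Stat. Phys. 136 (2009), 453.
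23. W. Zwerger (ed.), *The BCS–BEC Crossover and the Unitary Fermi Gas*, Lecture Notes in Physics 836, Springer, 2012.
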